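\documentclass[11pt]{report}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemma}[theo]{Lemma}
\newtheorem*{theono}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[theo]{Definition}
\newtheorem{rmk}[theo]{Remark}
\newcommand{\Hy}{\mathbb H^2}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\alt}{\operatorname{alt}}
\newcommand{\Fill}{\operatorname{Fill}}
\newcommand{\nei}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\E}{\mathcal E}
\newcommand{\step}[1]{\par\smallskip\noindent\underline{Step #1:}}
\title{Pants distance and hyperbolic volume\\ via alternations of splits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
De Capua estimated the distance covered in the pants graph of a surface $S$ by a train track splitting sequence, with constants depending on $S$ in an unspecified way. We give an estimate in terms of a simpler quantity: the number of times the cusps of the track change between right and left splits. The multiplicative constant is universal in the lower bound and linear in $|\chi(S)|$ in the upper bound. The proof replaces subsurface projections with a bounded cocycle.

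For a pseudo-Anosov map $\phi$ whose veering triangulation has $h$ hinge tetrahedra, we deduce that the volume of the mapping torus lies between $h/48$ and a universal multiple of $h\log(1+|\chi(S)|)$, and we show that the logarithm is needed. We also prove that the translation distance of $\phi$ in the pants graph is at most a universal multiple of $|\chi(S)|$ times the volume. For closed surfaces this is the optimal order of growth for the constant in Brock's theorem.
\end{abstract}

\chapter*{Preface}

The pants graph $\mathbf P(S)$ links the combinatorics of a surface $S$ to the geometry of 3-manifolds. Brock \cite{Br} proved that the volume of the mapping torus $M_\phi$ of a pseudo-Anosov map is comparable to the translation distance $|\phi|=\min_P d(P,\phi P)$ in $\mathbf P(S)$. Train tracks give a way of estimating such distances. Building on work of Masur, Mosher and Schleimer \cite{MMS}, De Capua \cite{DC} proved the following.

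\begin{theono}[De Capua]
Let $\bm\tau$ be a splitting sequence of birecurrent train tracks whose vertex cycles cut $S$ into pairs of pants or simpler pieces. Up to multiplicative and additive constants depending on $S$, the pants distance between its ends is the number of splits in a sequence $\mathcal U(\mathcal R(\mathcal C\bm\tau))$, obtained by adding corners, rearranging the moves and removing Dehn twists.
\end{theono}

Both results rest on the Masur--Minsky distance formula, and their constants are not explicit. Aougab, Taylor and Webb \cite{ATW} made that formula effective, and Brock's theorem with it. Their bounds for the formula are factorial in $n=|\chi(S)|$, and they show that its constants must grow at least exponentially. Polynomial constants are known for distances in the curve graph \cite{Ba}, and for the one-sided bound $d(P,P')=O(n^2)\log i(P,P')$ of Lackenby and Yazdi \cite{LY}. We know of no earlier two-sided estimate of pants distance with polynomial constants.

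Our estimate uses the following count. Follow a cusp of the track along the sequence, and write $R$ or $L$ whenever it takes part in a right or a left split. Let $\alt(\bm\tau)$ be the total number of changes of letter in these words. On a punctured torus this is essentially the length of a continued fraction. Here is Theorem \ref{thm:main} in its simplest case. Throughout, $K$ denotes a constant \emph{independent of the surface}.

\begin{theono}
Let $\bm\tau$ be a sequence of right and left splits of recurrent train tracks whose complementary regions are pairs of pants or simpler. If $P_0,P_N$ are pants decompositions adapted to its ends, then
\[
\tfrac1K\alt(\bm\tau)-Kn^2\ \le\ d(P_0,P_N)\ \le\ Kn\alt(\bm\tau)+Kn^2 .
\]
\end{theono}

The full statement covers every sequence allowed in \cite{DC}. If there are slides, one first passes to a sequence without them, and the additive error becomes $Kn^3$. Transverse recurrence is not needed.

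In one period of Agol's splitting sequence for $\phi$ \cite{Ag11} there are $2h$ changes of letter, where $h$ is the number of hinge tetrahedra of the veering triangulation. Theorem \ref{thm:vol} and Propositions \ref{prp:linear} and \ref{prp:log} give the following.

\begin{theono}
For every pseudo-Anosov map $\phi$ of a closed or punctured surface,
\[
\tfrac{v_3}{48}\,h\le\vol(M_\phi)\le Kh\log(n+1)
\qquad\text{and}\qquad
|\phi|\le Kn\vol(M_\phi),
\]
where $v_3=1.0149\ldots$ is the volume of the regular ideal tetrahedron. Neither $\log(n+1)$ nor $n$ can be replaced by a function of smaller order.
\end{theono}

For once-punctured torus bundles, Gu\'eritaud and Futer \cite{Gu} proved that the volume is comparable to $h$. Worden \cite{Wo} asked whether the ratio $\vol/h$ has universal lower and upper bounds when all singularities are punctures. He noted that $\vol\ge v_3h$ would follow from the angle structures of \cite{FG} and a conjecture of Casson, which remains open (see \cite{FPS}). The theorem gives a universal lower bound unconditionally, also for closed manifolds, and shows that there is no universal upper bound. It also shows that, in genus $g$, the best constant in Brock's inequality $|\phi|\le C\vol(M_\phi)$ has order exactly $g$. The main point there is the upper bound: the examples are Penner's \cite{Pe91}, and the growth of such constants was already studied in \cite{ATW}.

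Two questions are left open. We do not reach the conjectural constant $v_3$. And for distances, as opposed to translation distances, we only show that the best factor in the upper bound has order between $\log n$ and $n$.

Several ideas are borrowed. Building pants decompositions from orderings of edges is due to Lackenby and Yazdi \cite{LY}. Bounding a combinatorial distance from below by a volume cocycle goes back to Sleator, Tarjan and Thurston \cite{STT}. Our count was suggested by Wilber's second lower bound for binary search trees \cite{Wi}, in the geometric form of \cite{LW}. The pieces used for the upper bounds are akin to the shearing regions of \cite{SS}, and the random priorities in Chapter 3 come from \cite{SA}.

Chapter 1 fixes the terminology and attaches pants decompositions and 2-cycles to train tracks. Chapter 2 proves the distance estimate; its core is the cocycle of \S\ref{sec:levels} and \S\ref{sec:cochain}. Chapter 3 treats mapping tori.

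\chapter{Background}

\section{Surfaces and train tracks}

Let $S=\Hy/\Gamma$ be a connected, oriented hyperbolic surface of finite area, other than the thrice-punctured sphere, and let $n=|\chi(S)|$. We write $d$ for the distance in the usual pants graph. All constants implied by $O(\cdot)$ are universal.

For train tracks we follow \cite{PH,Mo,DC}. Complementary regions have negative index, and components which are simple closed curves are allowed. All tracks are \emph{generic}, that is, trivalent. A track has $O(n)$ switches, branches and components. It is \emph{recurrent} if it has positive integral weights satisfying the switch conditions. These may be taken with total $O(n^2)$: add up one vertex cycle through each branch, recalling that vertex cycles have weights at most $2$.

The tie neighbourhood $\nei(\tau)$ is drawn with one \emph{cusp} at each switch, pointing into the large branch end. The elementary moves cut $\nei(\tau)$ open starting from the cusps.
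\begin{itemize}
\item In a \emph{split}, the two cusps of a large branch \emph{meet}. The split is \emph{right} or \emph{left} if they pass each other, each keeping to its right or to its left. These are the \emph{parity splits}. It is \emph{central} if they collide and disappear.
\item In a \emph{slide}, one cusp overtakes another along a mixed branch.
\end{itemize}
Slides and parity splits preserve the set of cusps and the isotopy class of $\nei(\tau)$. A central split cuts $\nei(\tau)$ along an arc. A \emph{splitting sequence} $\bm\tau=(\tau_j)_{j=0}^N$ is a sequence of such moves. Positive weights on $\tau_N$ induce positive weights on every $\tau_j$.

We use two standard facts about the lift $\tilde\tau\subset\Hy$ of a track (\cite[\S3.3]{Mo}, \cite[\S2.2]{DC}).
\begin{itemize}
\item[(T1)] Train paths are embedded, and any two intersect in a connected set.
\item[(T2)] Train paths are quasi-geodesics.
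\end{itemize}

A track is \emph{ample} if each complementary region is a planar surface with at most three ends. If the last track of a splitting sequence is ample then all its tracks are, since the earlier regions are obtained by cutting the later ones along arcs.

\section{Pants decompositions from bands}

The following is a version of the construction in \cite[\S3]{LY}.

\begin{defin}
A \emph{band system} is a subsurface $F=F_0\cup b_1\cup\dots\cup b_m$ of $S$. Here $F_0$ is a disjoint union of $O(n)$ discs and annuli, the $b_i$ are $O(n)$ disjoint bands attached to $F_0$, and each component of $S\setminus F$ is planar with at most three ends. Given an order of the bands, put $F_i=F_0\cup b_1\cup\dots\cup b_i$. The multicurve \emph{defined} by this order consists of the isotopy classes of the essential components of all the $\partial F_i$.
\end{defin}

\begin{lemma}\label{lem:swap}
This multicurve is a pants decomposition. Exchanging two consecutive bands moves it a distance $O(1)$. Hence any two orders define pants decompositions at distance $O(n^2)$.
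\end{lemma}
\begin{proof}
Thicken the $F_i$ so that each lies in the interior of the next. Then the curves $\partial F_i$ are disjoint and cut $S$ into planar surfaces with at most three ends, so the essential ones form a maximal multicurve.

Exchanging $b_i$ and $b_{i+1}$ changes only $F_i$. The old and new $\partial F_i$ can be drawn to cross four times and to miss the other curves. Two pants decompositions crossing at most four times differ only in a subsurface of bounded complexity, where there are finitely many configurations up to homeomorphism.
\end{proof}

An ample track gives a band system, with a disc at each switch, a band along each branch and an annulus along each closed curve component. The pants decompositions defined by its orders are called \emph{adapted} to the track.

\section{Ideal cycles}

Let $\Omega\subset\Hy\cup\partial\Hy$ be a $\Gamma$-invariant set containing the fixed points of all nontrivial elements of $\Gamma$. Let $C_k(\Omega)$ be the space of real alternating chains on $(k+1)$-tuples of points of $\Omega$, modulo the action of $\Gamma$, with the quotient $\ell^1$-norm. For 2-cycles $z,z'$ put
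\[
\Fill(z,z')=\inf\{\|c\| : \partial c=z'-z\}.
\]
Unless stated otherwise, $\Omega=\partial\Hy$. Enlarging $\Omega$ does not increase $\Fill$.

In a triangulation $\T$ of $S$ the punctures are counted among the vertices, and they lift to parabolic points. A \emph{labelling} is an equivariant map from the lifted vertices to $\Omega$ which is the identity on parabolic points. Adding up the labels of one lift of each oriented triangle gives a 2-cycle.

\begin{lemma}\label{lem:label}
\begin{enumerate}
\item A labelling of $\T$ extends to any subdivision of $\T$ without changing the cycle.
\item If two labellings of $\T$ agree on all but $t$ triangles, their cycles have $\Fill\le3t$.
\end{enumerate}
In particular, the cycles of any two labelled triangulations are homologous.
\end{lemma}
\begin{proof}
For 1, give each new vertex the label of a vertex of the smallest old simplex containing it. This is a simplicial approximation of the identity. For 2, use the prism chain homotopy, averaged over the orderings of each simplex. The last claim follows by taking a common subdivision.
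\end{proof}

Orient every essential simple closed curve in an arbitrary way; no estimate below depends on this choice. Label each lift of such a curve by its forward endpoint. Given a pants decomposition $P$, cut each pair of pants into two hexagons along three seams. A lifted hexagon meets three lifted curves or punctures, so it determines a triple of labels. Let $z(P)$ be the sum of these triples.

If $P$ and the seams lie in the 1-skeleton of a triangulation, then $z(P)$ is the cycle of a labelling. Indeed, give a vertex on a curve the label of that curve, a vertex on a seam the label of either end, and any other vertex one of the three labels of its hexagon.

A band system has a \emph{standard triangulation} with $O(n)$ triangles. To obtain it, cut each annulus into a rectangle, regard the discs, rectangles and bands as polygons with vertices on $\partial F$, triangulate them by diagonals, and then triangulate the rest of $S$.

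\begin{lemma}\label{lem:fill}
\begin{enumerate}
\item For all pants decompositions, $\Fill(z(P),z(P'))=O(d(P,P'))$.
\item Let $P$ be defined by a band system, and let $z$ be the cycle of any labelling of its standard triangulation. Then $\Fill(z,z(P))=O(n^2)$.
\end{enumerate}
\end{lemma}
\begin{proof}
If $P,P'$ are adjacent, they differ in a one-holed torus or a four-holed sphere. Choose a triangulation containing both decompositions and their seams, with $O(1)$ triangles in that subsurface. The two labellings can be chosen to agree outside its interior. Lemma \ref{lem:label} gives 1.

Each $\partial F_i$ can be drawn to cross each edge of the standard triangulation $O(1)$ times. So $P$ lies in the 1-skeleton of a subdivision with $O(n^2)$ triangles. After $O(1)$ barycentric subdivisions the 1-skeleton also contains seams, chosen one at a time in each pair of pants. Lemma \ref{lem:label} gives 2.
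\end{proof}

\section{Hyperbolic volume}

Let $\|M\|$ be the simplicial volume of a compact 3-manifold with empty or toral boundary, relative to its boundary. We use the following results of Gromov and Thurston \cite[Chapters 5, 6]{Th}.
\begin{itemize}
\item[(V1)] If the interior of $M$ is hyperbolic of finite volume, then $\vol(M)=v_3\|M\|$.
\item[(V2)] Dehn filling does not increase $\|M\|$.
\item[(V3)] If $M$ is hyperbolic and all the filling slopes tend to infinity, the volumes of the fillings tend to $\vol(M)$.
\end{itemize}

\chapter{Alternations and pants distance}

\section{Alternations. The main statement}

\begin{defin}
The \emph{word} of a cusp in a splitting sequence $\bm\tau$ lists, in order, the parities $R$, $L$ of the parity splits in which it takes part. An \emph{alternation} is an occurrence of $RL$ or $LR$ as consecutive letters in the word of a cusp. Their total number is $\alt(\bm\tau)$.

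Given a track with positive integral weights, repeatedly split a large branch in the only way that gives positive weights. The total weight decreases, so the process ends with a union of closed curves. We call it a \emph{Euclidean sequence}. If $\tau_N$ is recurrent, choose positive integral weights on it with least total. We let $\E\bm\tau$ be any Euclidean sequence starting from $\tau_0$ with the induced weights.
\end{defin}

\begin{theo}\label{thm:main}
There is a universal constant $K$ with the following property. Let $\bm\tau=(\tau_j)_{j=0}^N$ be a splitting sequence on $S$ with $\tau_N$ recurrent and ample. Let $P_0,P_N$ be adapted to $\tau_0,\tau_N$. Then
\[
\tfrac1K\alt(\E\bm\tau)-Kn^3\ \le\ d(P_0,P_N)\ \le\ Kn\alt(\E\bm\tau)+Kn^3 .
\]
If $\bm\tau$ has no slides, the same holds with $\alt(\bm\tau)$ in place of $\alt(\E\bm\tau)$. If it has only parity splits, then in this second estimate $n^3$ may be replaced by $n^2$.
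\end{theo}

\begin{rmk}
The sequences in the main theorem of \cite{DC} satisfy these hypotheses, once they are made generic by uncombing. The assumption there is that every essential curve is a vertex cycle or crosses one. A region violating ampleness would contain two intersecting essential curves, both missing all vertex cycles, so neither could be a vertex cycle.

There are finitely many tracks up to homeomorphism. Hence an adapted pants decomposition lies at a distance bounded in terms of $S$ from the set of vertex cycles, in the graph $\mathbf P_+(S)$ of \cite{DC}. So the two theorems estimate the same quantity.
\end{rmk}

The end of a Euclidean sequence need not be ample, so we need one more definition. Suppose only that $\tau_0$ is ample. Up to isotopy, $\nei(\tau_0)$ is obtained from $\nei(\tau_j)$ by attaching disjoint bands, one for each central split made so far. Call them \emph{bridges}. Together with the discs, annuli and bands of $\tau_j$ they form a band system.

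A pants decomposition is \emph{adapted to stage $j$} if it is defined by an order in which the bridges come last, in reverse chronological order. If $\tau_j$ is ample, the bridges add no new curves, and this just means adapted to $\tau_j$.

\section{The upper bound}\label{sec:upper}

Suppose each cusp of a track is coloured $R$ or $L$. At each switch, \emph{mark} the large branch end and one small end. The small end is the one on the left of the cusp, facing the way it points, if the colour is $R$, and the one on its right if the colour is $L$. A branch is marked if both its ends are.

The marked branches form disjoint arcs and circles. So if they are placed first in the order, the pants decomposition depends only on the order of the remaining bands.

\begin{lemma}\label{lem:marked}
Place the marked branches first.
\begin{enumerate}
\item A parity split whose two cusps both have the colour of the split preserves, up to isotopy, the neighbourhood of the marked subgraph together with the unmarked bands attached to it. So it does not change the pants decomposition.
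\item Recolouring one cusp unmarks at most one branch and then marks at most one. Put a newly unmarked branch first among the unmarked ones, and keep the order of the others. Then the pants decomposition moves a distance $O(n)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Consider a right split of a horizontal branch. The marked ends form a path from the upper left to the lower right. One unmarked end is attached on each side of this path. After the split the same path is marked, now running along the new diagonal. The two unmarked ends have only moved along its two sides. This proves 1, the left case being symmetric.

In 2, unmarking changes nothing, since the branch could have been the last marked one. A newly marked branch is brought to the front by $O(n)$ exchanges, and Lemma \ref{lem:swap} applies.
\end{proof}

\begin{prop}\label{prp:upper}
Let $\bm\tau$ have no slides, with $\tau_0$ ample, and let $P_0,P_N$ be adapted to stages $0$ and $N$. Then $d(P_0,P_N)=O(n\alt(\bm\tau)+n^3)$. If there are no central splits, $n^3$ may be replaced by $n^2$.
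\end{prop}
\begin{proof}
In a block of parity splits, colour each cusp by its next letter in the block. If it has none, keep its current colour, chosen arbitrarily at the start. There is one recolouring for each alternation. By Lemma \ref{lem:marked}, and Lemma \ref{lem:swap} at the two ends, a block with $a$ alternations covers a distance $O(na+n^2)$.

A central split is a right split followed by deletion of the diagonal. Append this right split to the preceding block, which adds at most two alternations. The deletion costs nothing: place the diagonal just before the existing bridges, and place consecutively the branches which merge when it is deleted, starting with any that form a closed curve. There are $O(n)$ central splits, hence $O(n)$ blocks.
\end{proof}

\section{Lines and levels}\label{sec:levels}

This section and the next prove the following.

\begin{prop}\label{prp:lower}
Let $\bm\tau$ have no slides, with $\tau_0$ ample and $\tau_N$ recurrent. Let $P_0,P_N$ be adapted to stages $0$ and $N$. Then
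\[
\Fill(z(P_0),z(P_N))\ge\tfrac1{96}\alt(\bm\tau)-O(n^2).
\]
\end{prop}

Fix positive integral weights on $\tau_N$. They define a multicurve $Q$, possibly with parallel components, which we draw in $\nei=\nei(\tau_0)$ transversely to the ties. From each cusp of $\nei$ draw a \emph{ray} in the interior of $\nei\setminus Q$, transverse to the ties, which follows the component of $Q$ immediately on its right and spirals towards it. All rays approaching a given side of a given component run in the same direction, so the rays can be drawn disjointly.

Now pass to the universal cover. The lifts of components of $Q$ are called \emph{strands}. A \emph{side} is a smooth arc $\sigma$ of $\partial\tilde\nei$ between two consecutive cusps. We picture it vertically, with its complementary region on the left. It has a lower and an upper cusp, which it shares with sides $\sigma^-$ and $\sigma^+$. The sides $\sigma,\sigma^-,\sigma^+$ are distinct, as no region is a monogon or a bigon. Let $L(\sigma)$ be the union of $\sigma$ and the rays from its two cusps.

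A \emph{line} is a strand or some $L(\sigma)$. Each line follows a bi-infinite train path in $\tilde\tau_0$. So it meets each tie at most once and has two distinct endpoints at infinity. Lines do not cross: two of them are disjoint, unless they belong to adjacent sides and share a ray.

Let $\Omega$ be $\Hy\cup\partial\Hy$ with the lines removed from $\Hy$. Each line divides $\Omega$ into two \emph{half-planes}. Here each half-plane receives its arc at infinity with the initial endpoint included and the final one excluded, in the anticlockwise direction. Since lines do not cross, \emph{two half-planes which share a point, and both miss some other point, are nested}. We use this repeatedly. Let $H(\sigma)$ be the half-plane to the right of $L(\sigma)$. Note that $H(\sigma)$, $H(\sigma^+)$, $H(\sigma^-)$ are disjoint.

\begin{lemma}\label{lem:O}
If $\sigma\ne\sigma'$ and $H(\sigma)\subset H(\sigma')$, then $L(\sigma')$ traverses no branch of $\sigma$.
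\end{lemma}
\begin{proof}
A tie in the middle of such a branch has one endpoint in the interior of $\sigma$, which lies on no other line. The rest of the tie is strictly to the right of $L(\sigma)$, hence of $L(\sigma')$.
\end{proof}

\begin{defin}
A \emph{level} at $\sigma$ is a pair of distinct strands $\ell^-,\ell^+$ which traverse all branches of $\sigma$, with $\ell^-$ nearer to $\sigma$, such that
\begin{equation}\label{eq:level}
\text{every branch of $\tilde\tau_0$ traversed by both $\ell^-$ and $\ell^+$ is traversed by $L(\sigma)$.}
\end{equation}
We write $H(\ell^\pm)$ for the half-planes they bound away from $\sigma$. Thus $H(\ell^+)\subset H(\ell^-)\subset H(\sigma)$.
\end{defin}

\begin{lemma}\label{lem:levels}
There is a $\Gamma$-invariant family of levels, with a finite number of orbits which is at least $\frac12\alt(\bm\tau)-O(n)$, such that:
\begin{enumerate}
\item the levels at each side can be listed so that $H(\ell_{i+1}^-)\subset H(\ell_i^+)$;
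\item the two strands of each level follow disjoint train paths in $\tilde\tau_N$.
\end{enumerate}
\end{lemma}
\begin{proof}
At any stage, the \emph{window} of a lifted cusp is the set of strands passing through its switch. The cusp lies in a gap between two consecutive strands of its window, and these two strands never change. As there are no slides, the window changes only when the cusp meets another one. At that moment the two have the same window. After a parity split, each keeps the part on its own side of the other's gap. So windows only shrink, and we have:
\begin{itemize}
\item[(W)] When two cusps meet, every strand in their window passes through the switches which these cusps occupy in $\tilde\tau_0$.
\end{itemize}

\step{1} from an alternation to a level.
There are at least $\frac12\alt(\bm\tau)-O(n)$ occurrences of $RL$. Each gives an orbit of triples $(s,w,v)$ of lifted cusps, where $s$ meets $w$ in a right split and next meets $v$ in a left split. Picture $s$ pointing upwards. In the window of the first meeting, the gaps of $w,s,v$ occur in this order from left to right.

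Let $\ell^w$ and $\ell^0$ be the strands just left and just right of the gap of $w$. Let $\ell^-$ be the strand just left of the gap of $s$, and $\ell^+$ the strand just right of the gap of $v$. By (W), in $\tilde\tau_0$ all four pass through $s$ and $w$, and $\ell^0,\ell^-,\ell^+$ also pass through $v$.

The strands $\ell^-,\ell^+$ take different small branches at $s$ and at $v$. By (T1), their intersection is the train path $\pi$ from $s$ to $v$. This path contains $w$ and is contained in $\ell^0$. Likewise $\ell^w$ and $\ell^+$ intersect in the part of $\pi$ from $s$ to $w$, so $w$ points downwards.

Let $\sigma$ be the side with lower cusp $w$. The ray from $w$ follows $\ell^w$. The strand $\ell^0$ is adjacent to $\sigma$ throughout, so the ray from the upper cusp of $\sigma$ follows $\ell^0$. Hence $L(\sigma)$ traverses all of $\pi$, which is \eqref{eq:level}. So $(\ell^-,\ell^+)$ is a level at $\sigma$, unless $\sigma$ extends beyond $v$.

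\step{2} the two properties, and the count.
Let $(s',w,v')$ be another triple with the same $w$, and suppose $w$ meets $s$ before $s'$. After meeting $s$, the window of $w$ has $\ell^-$ as its rightmost strand. Both strands attached to $(s',w,v')$ belong to this window. This gives property 1. It also shows that $v'\ne v$, and that distinct triples give distinct levels.

If $\sigma$ extends beyond $v$, then $\sigma$ is the side running past the switch of $v$ on the left. So $v$ determines $w$, and then the whole triple. Only $O(n)$ orbits are lost in this way.

Just before $s$ meets $v$, the strands $\ell^\pm$ share exactly the large branch between these cusps. The left split separates them, and later splits do not bring them together again. This gives property 2.
\end{proof}

\section{A cochain with bounded coboundary}\label{sec:cochain}

For each side $\sigma$, let $e(\sigma)$ be its lowest branch, and let $t(\sigma)$ be a tie in the middle of $e(\sigma)$. A half-plane $J\subset H(\sigma)$ is \emph{remote} for $\sigma$ if its boundary line does not traverse $e(\sigma)$. The closure of $J$ then misses $t(\sigma)$.

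A remote $J$ is \emph{upper} if its boundary, as a train path, meets some train path leaving $e(\sigma)$ upwards. It is \emph{lower} if the same holds downwards. Let $U(\sigma)$ be the union of the upper half-planes.

\begin{lemma}\label{lem:U}
A remote half-plane is contained in $U(\sigma)$ or disjoint from it. A lower one is disjoint from it.
\end{lemma}
\begin{proof}
Let $J\subset J'$ be remote. A path from $t(\sigma)$ to $\partial J$ must meet $\partial J'$. So if $J$ is upper, or lower, then so is $J'$. No $J$ is both: otherwise some train path through $e(\sigma)$ would meet $\partial J$ before and after $e(\sigma)$, contradicting (T1).

Now suppose a remote $J$ meets an upper half-plane. The two are nested, and the larger is upper, so $J\subset U(\sigma)$. If $J$ were lower, the larger one would be both upper and lower.
\end{proof}

A level $\lambda=(\ell^-,\ell^+)$ at $\sigma$ divides $\Omega$ into four sets:
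\[
\mathsf A=H(\sigma^+)\cup\bigl(H(\ell^+)\cap U(\sigma)\bigr),\qquad
\mathsf C=H(\sigma)\setminus H(\ell^-),\qquad
\mathsf D=H(\ell^-)\setminus H(\ell^+),
\]
and the remainder $\mathsf B$. A point of $\mathsf A\cup\mathsf B$ is either \emph{behind}, meaning outside $H(\sigma)$, or \emph{beyond}, meaning in $H(\ell^+)$. Say that $\lambda$ \emph{detects} the triple $(x,y,u)$ if $u\in\mathsf C$, one of $x,y$ is in $\mathsf A$, and the other is in $\mathsf B$.

The next lemma is the reason why our constants do not depend on $S$.

\begin{lemma}\label{lem:pin}
Suppose levels $\lambda$ at $\sigma$ and $\lambda'$ at $\sigma'$ both detect $(x,y,u)$. Suppose that each of $x,y$ is behind for both levels or beyond for both. Then $\sigma=\sigma'$.
\end{lemma}
\begin{proof}
Write $H,e,t,\ell^\pm$ for the data of $\lambda$, and use primes for $\lambda'$. Let $X$ be the complementary region along $\sigma$. Assume $\sigma\ne\sigma'$.

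\step{1} $x$ and $y$ are both behind.
The half-planes $H,H'$ share $u$ and miss $x$, so we may assume $H\subset H'$. Then $X\subset H'$. The complement $J$ of $H'$ contains $x$ and $y$, and exactly one of these lies in $H(\sigma^+)$. As $J$ and $H(\sigma^+)$ both miss $X$, they are nested, and so $H(\sigma^+)\subset J$.

Thus $L(\sigma')$ separates $H(\sigma^+)$ from $H$, and must contain their common ray. This forces $\sigma'=\sigma^+$, contradicting $H\subset H'$. Note that the only property of $u$ used in this step is $u\in H\cap H'$.

\step{2} $x$ is behind and $y$ is beyond (the opposite case is symmetric).
Again we may assume $H\subset H'$. The half-planes $H({\ell'}^-)$ and $H$ share $y$ and miss $x$, and only the second contains $u$. So $H({\ell'}^-)\subset H\subset H'$, and $L(\sigma)$ crosses the tie $t'$. By Lemma \ref{lem:O}, $e'$ is not a branch of $\sigma$. Hence the crossing lies on the ray which $L(\sigma)$ shares with $L(\sigma^\epsilon)$, for some sign $\epsilon$.

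The endpoint of $t'$ on $\sigma'$ is then strictly to the right of $L(\sigma^\epsilon)$. So the complement of $H'$ is contained in $H(\sigma^\epsilon)$. For the level $\lambda$, therefore, $x\in\mathsf A$ if $\epsilon=+$ and $x\in\mathsf B$ if $\epsilon=-$.

The strand ${\ell'}^+$ does not traverse $e$. Otherwise ${\ell'}^-$, which separates it from $\sigma$, would traverse $e$ too. Then so would $L(\sigma')$ by \eqref{eq:level}, contradicting Lemma \ref{lem:O}. So $H({\ell'}^+)$ is remote for $\sigma$. Its boundary shares the branch $e'$ with the ray above, so it is upper if $\epsilon=+$ and lower if $\epsilon=-$. It contains $y$. By Lemma \ref{lem:U}, the points $x$ and $y$ are both in $\mathsf A$ or both in $\mathsf B$, a contradiction.

\step{3} $x$ and $y$ are both beyond.
Exactly one of them lies in $U(\sigma)$. By Lemma \ref{lem:U}, if a half-plane in $H$ contains both, its boundary traverses $e$. The same holds for $H'$ and $e'$.

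The half-planes $H(\ell^-)$ and $H({\ell'}^-)$ share $x$ and miss $u$, so we may assume $H({\ell'}^-)\subset H(\ell^-)$. Then both ${\ell'}^\pm$ traverse $e$, and so does $L(\sigma')$ by \eqref{eq:level}. The end of $t$ opposite to $\sigma$ lies past ${\ell'}^-$, hence strictly to the right of $L(\sigma')$. Since $L(\sigma')$ crosses $t$ once, $H'$ misses $X$. So $H$ and $H'$ are nested, and Lemma \ref{lem:O} forces $H'\subset H$.

Now $H(\ell^-)$ and $H'$ share $x$ and miss $X$, and only the second contains $u$. So $H(\ell^-)\subset H'$. Therefore both $\ell^\pm$ traverse $e'$, and so does $L(\sigma)$. As $H'\subset H$, this contradicts Lemma \ref{lem:O}.
\end{proof}

Let $g_\lambda$ be the alternating function on $\Omega^3$ which equals $1$ on $\mathsf A\times\mathsf B\times\mathsf C$ and vanishes on triples not meeting all three sets. From the family of Lemma \ref{lem:levels}, discard the first level at each side. What remains has $m\ge\frac12\alt(\bm\tau)-O(n)$ orbits. Define
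\[
G=\sum_\lambda g_\lambda ,
\]
where the sum is over the remaining levels.

\begin{lemma}\label{lem:48}
This sum is finite on every triple. The function $G$ is $\Gamma$-invariant, and $|\delta G|\le48$.
\end{lemma}
\begin{proof}
Given three points, there are $3$ choices for the one in $\mathsf C$, and $4$ ways of declaring the other two behind or beyond. By Lemma \ref{lem:pin}, the levels with $g_\lambda\neq0$ on this triple belong to at most $12$ sides. Each side has finitely many levels. Invariance is clear.

On a quadruple, $\delta g_\lambda$ is $\pm1$ if there is one point in each of $\mathsf A,\mathsf B,\mathsf C,\mathsf D$, and is $0$ otherwise. There are $4$ choices for the point in $\mathsf D$, and then at most $12$ sides. The sets $\mathsf D$ of the levels at one side are disjoint, so each choice leaves at most one level.
\end{proof}

Let $\T_0,\T_N$ be the standard triangulations of the band systems at stages $0$ and $N$. Take the discs and bands slightly thicker than the tie neighbourhoods, and the vertices off the lines. Label each lifted vertex by itself, and let $z_0,z_N\in C_2(\Omega)$ be the resulting cycles.

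\begin{lemma}\label{lem:eval}
$G(z_0)=0$ and $|G(z_N)|=m$.
\end{lemma}
\begin{proof}
\step{1} the cycle $z_0$.
No line separates two points of one complementary region of $\tilde\nei$. So a triangle with $g_\lambda\ne0$ lies in the disc of a switch. Its vertices $x\in\mathsf A$, $y\in\mathsf B$, $u\in\mathsf C$ lie in the three regions around that switch. Let $f_x$ be the branch at this switch between $u$ and $x$, and $f_y$ the one between $u$ and $y$. A line traverses a branch exactly when it separates the two adjacent regions.

If $x$ were beyond, both $\ell^\pm$ would traverse $f_x$ and $L(\sigma)$ would not, contradicting \eqref{eq:level}. So $x$ is behind, and likewise $y$. Thus $L(\sigma)$ traverses $f_x$ and $f_y$, while $\ell^-$ traverses neither. These are therefore consecutive branches of $L(\sigma)$ outside $\sigma$, and they lie on the same ray. It follows that $x,y$ are both in $H(\sigma^+)\subset\mathsf A$ or both in $H(\sigma^-)\subset\mathsf B$. This is a contradiction, so $G(z_0)=0$.

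\step{2} an auxiliary cocycle.
Define $q_\sigma$ in the same way as $g_\lambda$, using the three sets
\[
H(\sigma^+),\qquad \Omega\setminus\bigl(H(\sigma^+)\cup H(\sigma)\bigr),\qquad H(\sigma).
\]
They partition $\Omega$, so $\delta q_\sigma=0$. By Step 1 of Lemma \ref{lem:pin}, the sum $\bar q_\sigma=\sum_{\gamma\in\Gamma}q_{\gamma\sigma}$ is finite on every triple. It is an invariant cocycle, so $\bar q_\sigma(z_N)=\bar q_\sigma(z_0)$ by Lemma \ref{lem:label}.

A lifted triangle of $\T_0$ with $q_\sigma\ne0$ lies at a switch where $L(\sigma)$ and $L(\sigma^+)$ diverge. By (T1), the only such switch is that of the upper cusp of $\sigma$. The three sets occur in cyclic order around its disc. Hence $\bar q_\sigma(z_0)=\pm1$, with a sign depending only on the orientation of $S$.

\step{3} the cycle $z_N$.
Two strands which meet a common lifted triangle of $\T_N$ have intersecting train paths in $\tilde\tau_N$. So, by Lemma \ref{lem:levels}, no triangle meets both strands of a level.

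Let $\lambda$ be a remaining level at $\sigma$. Applying this observation to $\lambda$, no triangle has a vertex in $\mathsf C$ and a vertex beyond. Applying it to the discarded first level at $\sigma$, no triangle has a vertex behind and a vertex in $H(\ell^-)$. Therefore $g_\lambda=q_\sigma$ on every lifted triangle of $\T_N$. By Step 2, the $m$ orbits of levels all contribute $1$ to $G(z_N)$, or all contribute $-1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prp:lower}]
Lemmas \ref{lem:48} and \ref{lem:eval} give $\Fill(z_0,z_N)\ge m/48$ in $C_*(\Omega)$. Now apply Lemma \ref{lem:fill}(2) at both ends.
\end{proof}

\section{Proof of the main statement}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The estimates in terms of $\alt(\bm\tau)$ follow from Propositions \ref{prp:upper} and \ref{prp:lower} and Lemma \ref{lem:fill}(1).

In general, apply the same results to $\E\bm\tau$, which has no slides and ends with a recurrent track. Let $P^*$ be adapted to its last stage. It remains to show that $d(P_N,P^*)=O(n^3)$.

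Draw the multicurve given by the chosen weights in $\nei(\tau_j)$. Starting from a cusp and following the gap between two strands, one reaches another cusp along a \emph{gap arc}. These arcs are disjoint, and they cut $\nei(\tau_j)$ into annuli. Let $\mathcal B_j$ be the band system formed by these annuli and one band across each gap arc.

A slide or a parity split only shortens gap arcs, and a central split cuts along one of them completely. This has two consequences. First, a pants decomposition adapted to the last stage of a Euclidean sequence from $\tau_j$ is defined by an order of $\mathcal B_j$. Second, $\mathcal B_N$ is obtained from $\mathcal B_0$, up to isotopy, by deleting bands.

Let $P^{**}$ be adapted to the last stage of a Euclidean sequence from $\tau_N$. Placing the deleted bands last shows that $P^{**}$ is also defined by an order of $\mathcal B_0$. So $d(P^*,P^{**})=O(n^2)$ by Lemma \ref{lem:swap}. The total weight on $\tau_N$ is $O(n^2)$, so this Euclidean sequence has $O(n^2)$ splits. Proposition \ref{prp:upper} gives $d(P_N,P^{**})=O(n^3)$.
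\end{proof}

\chapter{Volumes of mapping tori}

\section{Periodic splitting sequences}

Let $\phi$ be a pseudo-Anosov map of $S$. A \emph{periodic sequence} for $\phi$ is a bi-infinite sequence $(\tau_j)$ of parity splits of tracks with compatible positive real weights, such that:
\begin{itemize}
\item the complementary regions are discs or once-punctured discs;
\item for some $p$ we have $\tau_{j+p}=\phi(\tau_j)$ for all $j$, with the weights divided by the stretch factor.
\end{itemize}
Agol \cite[Theorem 3.5]{Ag11} proved that maximal splitting produces such a sequence. The weights tend to $0$ in one direction and to $\infty$ in the other. So each branch is created and later split, and each cusp has a bi-infinite word. Let $2h$ be the number of alternations whose second letter falls in a given period.

\begin{rmk}
The number $h$ counts the hinges of Agol's veering triangulation. That triangulation has one tetrahedron for each split in a period, and each edge is coloured by the parity of the split creating the dual branch. A tetrahedron is a \emph{hinge} if the branch being split and the new branch have different colours.

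A branch created by a right split has two left small ends, and each remains so until it becomes large. A left small end can become large only in a right split. The same holds with left and right exchanged. Hence the large branch end at a cusp has the colour of that cusp's last split. So a hinge accounts for two alternations, and any other tetrahedron for none. Splits of distinct large branches commute, so $h$ does not depend on the order in which they are performed.
\end{rmk}

\begin{theo}\label{thm:vol}
There is a universal constant $K$ such that
\[
\tfrac{v_3}{48}\,h\le\vol(M_\phi)\le Kh\log(n+1)
\qquad\text{and}\qquad |\phi|\le Knh .
\]
In particular, $|\phi|\le48Kn\vol(M_\phi)$.
\end{theo}
\begin{proof}
\step{1} the translation distance.
Colour each cusp by its next letter, and mark branches as in \S\ref{sec:upper}. Perform the recolourings one at a time, in a periodic order. There are $2h$ in each period.

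Every branch is marked when it is created, so we may order the unmarked branches by the time they last became unmarked, most recent first. This rule is periodic, and it is the updating rule of Lemma \ref{lem:marked}. It gives a pants decomposition $P$ and a path of length $O(nh)$ from $P$ to $\phi P$.

\step{2} the lower bound on volume.
Take a real relative fundamental cycle of the compact core of $M_\phi$, with norm at most $\|M_\phi\|+\varepsilon$. Lift each of its simplices to the infinite cyclic cover, whose deck group is generated by $t$. Modulo the boundary of the cover, the boundary of the lifted chain projects to zero, so it has the form $(t-1)z'$. The chain $z'$ is a relative cycle, as $t-1$ is injective on chains. By the Wang sequence it represents the fundamental class of the fibre, after a change of sign if necessary.

The group $\pi_1M_\phi$ acts on $\partial\Hy$ extending the action of $\Gamma$, and each peripheral subgroup fixes a parabolic point. Choose an equivariant map of sets from the universal cover of the core to $\partial\Hy$ which sends each boundary component to its parabolic point. Applying it to the vertices of our simplices gives $c\in C_3(\partial\Hy)$ and a cycle $z$ with
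\[
\partial c=\phi z-z,\qquad \|c\|\le\|M_\phi\|+\varepsilon .
\]
Let $P$ be adapted to $\tau_0$. Both $z$ and $z(P)$ are images of relative fundamental cycles of the fibre under equivariant labellings. So they are homologous, by the prism argument of Lemma \ref{lem:label}. Proposition \ref{prp:lower}, applied to $k$ periods, gives
\[
\frac{kh}{48}-O(n^2)\le\Fill\bigl(z(P),\phi^kz(P)\bigr)\le k\|c\|+2\Fill(z,z(P)).
\]
Divide by $k$, let $k\to\infty$ and $\varepsilon\to0$, and use (V1).

\step{3} a formula for the volume.
By (V2), for the upper bound we may puncture all disc regions. There are still $O(n)$ switches. Each $\tau_j$ is now dual to an ideal triangulation, and the splits in a period give a layered ideal triangulation of $M_\phi$.

Let $\Omega$ be the set of fixed points of nontrivial elements of $\Gamma$. Send each attracting or parabolic fixed point to the corresponding point of $\partial\mathbb H^3$ for the hyperbolic structure of $M_\phi$. The signed volume of ideal tetrahedra pulls back to a $\phi$-invariant cocycle $\operatorname{Vol}$ on $C_3(\Omega)$, bounded by $v_3$.

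The complex $C_*(\Omega)$ has $H_3=0$. Indeed, $\Gamma$ acts freely on the full simplex with vertex set $\Omega$, except on disjoint vertices and edges with infinite cyclic stabilisers. So this group is the third homology of $\Gamma$ relative to a family of cyclic subgroups, and $H_3(\Gamma)=H_2(\mathbb Z)=0$. Therefore $\operatorname{Vol}(c)$ depends only on $\partial c$. Comparing with the layered triangulation, we get
\[
\vol(M_\phi)=|\operatorname{Vol}(c)|\le v_3\|c\|
\]
whenever $\partial c=\phi z-z$ and $z$ is homologous to the cycle of an ideal triangulation. It remains to find such a $z$ with $\Fill(z,\phi z)=O(h\log(n+1))$.

\step{4} choice of the cycle.
The edges dual to the unmarked branches cut $S$ into \emph{pieces}. These are ideal polygons, and annuli with corners on both boundary components. Each piece has $O(n)$ corners. Give the corners independent uniform priorities in $[0,1]$. In each piece, repeatedly cut off the corner of least priority along the chord joining its current neighbours.

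In a polygon, continue until it is triangulated. In an annulus, treat the two boundary components separately, until each has one corner left. Then cone the two remaining loops to an endpoint of the axis of the core, chosen at random. Let $z$ be the expected sum of the resulting triangles.

Any 2-cycle supported in one piece bounds a 3-chain of no greater norm: cone it to a vertex of the polygon, or to an endpoint of the axis of the annulus. In particular $z$ has the required homology class.

A triangle is cut off over a run of $r$ consecutive corners exactly when the corners flanking the run have higher priority than all corners in it. If the two flanking corners are distinct, this has probability $2/((r+1)(r+2))$. There are only $O(1)$ other triangles in a piece. A given corner lies in, or flanks, at most $r+2$ runs of length $r$. So the expected number of triangles whose run contains or is flanked by a given corner is $O(\log(n+1))$.

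Suppose a piece is cut along one more edge. Use the same priorities before and after, except at the corners at the ends of that edge. The triangles whose runs and flanks avoid these corners are unchanged. Coning the difference shows that the old and new cycles have $\Fill=O(\log(n+1))$. By Lemma \ref{lem:marked}, splits do not change the pieces, and each recolouring adds at most one cutting edge and removes at most one. Summing over a period gives $\Fill(z,\phi z)=O(h\log(n+1))$.
\end{proof}

\section{Sharpness}

We use Penner's construction \cite{Pe88}. Suppose two multicurves in minimal position fill $S$. Then a product of positive twists about the components of the first and negative twists about those of the second, in which every component occurs, is pseudo-Anosov. Its attracting lamination is fully carried by the track obtained by smoothing the crossings. An unpunctured complementary $2k$-gon with $k\ge3$ gives a $k$-pronged singularity.

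\begin{lemma}\label{lem:prong}
Let $S$ be closed. Suppose $\phi$ fixes a $k$-pronged singularity and rotates its prongs by one step. Then $|\phi|\ge k/2-2$.
\end{lemma}
\begin{proof}
Given $P$, let $\beta$ be the geodesic multicurve formed by those $\alpha\in P$ with $\phi\alpha\in P$. Then $d(P,\phi P)\ge|P\setminus\beta|$.

Let $\Pi$ be the ideal $k$-gon, complementary to the attracting lamination, which corresponds to the singularity. A lift of $\phi$ shifts by one step the $k$ arcs into which the vertices of a lift $\tilde\Pi$ divide $\partial\Hy$. So a geodesic with at least two of these vertices on each side crosses its own image. Since $i(\alpha,\phi\alpha)=0$ for $\alpha\in\beta$, every arc of $\beta\cap\Pi$ cuts off a single ideal vertex.

Cutting off a vertex replaces a cusp by two corners. Hence the central piece of $\Pi\setminus\beta$ has index $1-k/2$. Let $Y$ be the component of $S\setminus\beta$ containing it. The lamination cuts $Y$ into pieces of nonpositive index, whose indices add up to $\chi(Y)$. So $|\chi(Y)|\ge k/2-1$. Finally, $P$ cuts the connected surface $Y$ into $|\chi(Y)|$ pairs of pants, which takes at least $|\chi(Y)|-1$ curves of $P\setminus\beta$.
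\end{proof}

\begin{prop}\label{prp:linear}
There is a universal $K$ such that, on the closed surface of genus $g\ge2$,
\[
\frac gK\le\sup_\phi\frac{|\phi|}{\vol(M_\phi)}\le Kg .
\]
\end{prop}
\begin{proof}
The upper bound is Theorem \ref{thm:vol}. For the lower bound we may take $g$ large, and we use examples of the kind introduced in \cite{Pe91}.

View $S$ as the boundary of a thick disc with $g$ holes arranged in a ring. Let $\rho$ be the rotation by $2\pi/g$, which fixes two poles. Let $b_i$ go around the $i$-th hole, let $a_i$ go through that hole and around the outer rim, and let $c_i$ go through the holes $i$ and $i+1$. Put $\phi=\rho\,T_{a_1}T_{c_1}T_{b_1}^{-1}$.

Then $\phi^g$ arises from Penner's construction for $\{a_i,c_i\}$ and $\{b_i\}$. Each pole lies in a complementary $2g$-gon, on which $\phi$ agrees with $\rho$. By Lemma \ref{lem:prong}, $|\phi|\ge g/2-2$.

It remains to bound the volume. The surface minus its poles is a cyclic chain of $g$ copies of a fixed sector. The mapping torus of the shift on the infinite chain is $\Sigma\times\R$, where $\Sigma$ is the quotient surface and the flow lines are the $\R$-factors. Place $a_1,c_1,b_1$ in fibres of this mapping torus. They form a compact link which does not depend on $g$.

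The mapping torus of $\rho$ minus the polar orbits is the quotient of $\Sigma\times\R$ by the time-$g$ map of the flow. So, for large $g$, the exterior of the link in this quotient does not depend on $g$ either. As $M_\phi$ is a Dehn filling of this exterior, (V1) and (V2) bound its volume.
\end{proof}

The next examples are fillings of rod complements in the 3-torus. Volumes of such complements were related to continued fractions by Do, Hui and Purcell \cite{DHP}.

\begin{prop}\label{prp:log}
For infinitely many $n$ there is a pseudo-Anosov map $\phi$ of the $n$-punctured torus, with no unpunctured singularities, such that $h=2$ and $\vol(M_\phi)\ge3\log n$.
\end{prop}
\begin{proof}
Let $m\ge2$, and take the Fibonacci numbers $j=F_{2m}$ and $n=F_{2m+1}\le3^m$. In $\R^2/\mathbb Z^2$ let $a=\{y=0\}$ and $b_i=\{x=i/n\}$, and puncture the centres of the $n$ complementary rectangles. Let $\rho$ be the translation by $(j/n,0)$, and put $\phi=T_a^kT_{b_0}^{-k}\rho$ with $k\geq1$. Since $j$ and $n$ are coprime, $\phi^n$ arises from Penner's construction.

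\step{1} $h=2$.
Smooth each crossing into a large branch, to get a $\rho$-invariant track $\tau$ whose regions are punctured bigons. Splitting all large branches along $a$ to the right, $n$ times over, turns $\tau$ into $T_a\tau$. One left split at the crossing with $b_0$ turns $\tau$ into $T_{b_0}^{-1}\tau$. This gives a periodic sequence for $\phi$. In each period every cusp receives a block of letters $R$, and then exactly two cusps receive a block of letters $L$. So there are four alternations per period.

\step{2} the volume.
The manifold $M_\phi$ is a Dehn filling of the complement $N$ of three disjoint closed geodesics in the flat 3-torus. These are $a$, $b_0$ and the orbit $o$ of the punctures, with directions $(1,0,0)$, $(0,1,0)$ and $(j,0,n)$ in suitable coordinates. The complement of three such geodesics with independent directions is hyperbolic \cite{Hu}. By (V3), $\vol(M_\phi)\to\vol(N)$ as $k\to\infty$.

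The tori $\{y=\text{const}\}$ are punctured once by $b_0$, and two of them contain $a$ and $o$. Put
\[
R=\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad L=\begin{pmatrix}1&0\\1&1\end{pmatrix},\qquad J=\begin{pmatrix}0&-1\\1&0\end{pmatrix},\qquad W=(LR)^m .
\]
The second column of $W$ is $(j,n)$. So filling $a$ and $o$ suitably gives the once-punctured torus bundle with monodromy $R^2WL^2W^{-1}$.

In $\mathrm{PSL}_2(\mathbb Z)$ we have $W^{-1}=JWJ$, $LJL=R$ and $RJR=L$. Writing $W=L(RL)^{m-1}R$ between the two letters $J$, we find that the monodromy is conjugate to $(LR)^{m+2}(RL)^{m-1}$. This cyclic word has $4m$ syllables. By \cite[Appendix B]{Gu}, such a bundle has volume at least $v_3$ times the number of syllables. So $\vol(N)\ge4mv_3$ by (V2), and $\vol(M_\phi)\ge4m\ge3\log n$ for large $k$.
\end{proof}

\begin{rmk}
Agol \cite{Ag03} proved that $\vol(M_\phi)=O(|\phi|)$. Apply this to high powers of the maps in Proposition \ref{prp:log}. It follows that the factor $n$ in the upper bound of Theorem \ref{thm:main} cannot be replaced by one of order smaller than $\log n$, whatever the additive error. We do not know its optimal order.
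\end{rmk}

\end{document}
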